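\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mean}[2]{\langle #1\rangle_{#2}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Gradient blow-up at prescribed points]{Gradient blow-up at prescribed boundary points for the diffusive Hamilton--Jacobi equation in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $u_t-\Delta u=|\nabla u|^p$, $p>2$, with zero Dirichlet data in a smooth bounded domain of $\R^n$, $n\ge2$. Single-point gradient blow-up (GBU) was known for certain symmetric planar domains, at a local minimum of the curvature. We prove that in every domain, every nonempty finite subset of the boundary is the GBU set of some solution. We also prove that single-point GBU, with an explicit rate and tangential profile, occurs for an open and dense set of blow-up data. In the opposite direction, in a generic star-shaped domain all GBU sets have dimension zero, so arbitrary closed sets cannot be prescribed. The proofs rest on a second order expansion of $u_\nu^{2-p}$, valid at every GBU point of every solution.
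\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and first results}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain of class $C^\infty$ and let $p>2$. This paper concerns the location of the singularities of
\begin{equation}\label{pb}
\left\{\begin{array}{rcll}
u_t-\Delta u&=&|\nabla u|^p,& x\in\Omega,\ t>0,\\
u&=&0,& x\in\partial\Omega,\ t>0,\\
u(x,0)&=&u_0(x),& x\in\Omega.
\end{array}\right.
\end{equation}
The data belong to $X_+=\{v\in C^1(\overline\Omega);\ v\ge0,\ v|_{\partial\Omega}=0\}$, which carries the $C^1$ topology. The maximal classical solution exists up to a time $T=T(u_0)\in(0,\infty]$ and is bounded. If $T<\infty$, its gradient blows up on the nonempty closed set
$$GBUS(u_0)=\Bigl\{a\in\overline\Omega;\ \limsup_{x\to a,\ t\to T}|\nabla u(x,t)|=\infty\Bigr\},$$
which lies in $\partial\Omega$ by \cite{SZ}. We refer to \cite[Section 40]{QS} for background.

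Li and Souplet \cite{LS} obtained the first solutions with a single GBU point, in disks and in symmetric planar domains with a flat piece of boundary; see \cite{AS1} for nonlinear diffusion. Esteve \cite{E} extended this to a class of symmetric planar domains that includes ellipses. There the GBU point lies on the axis of symmetry and is a local minimum of the curvature, and it is asked in \cite[Remark 1.3]{E} whether other points are possible. These works use the monotonicity of $u$ along the boundary.

For $n=2$, $p\le3$ and symmetric solutions near a flat boundary, Porretta and Souplet \cite{PS} found the tangential profile $|x|^{-2/(p-2)}$. Filippucci, Pucci and Souplet \cite{FPS} determined the normal profile of general solutions. Attouchi and Souplet \cite{AS2} proved the rate $(T-t)^{-1/(p-2)}$ for time-increasing solutions in convex domains when $p<3$. In one dimension, Mizoguchi and Souplet \cite{MS} classified all rates and profiles, together with their stability.

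Our first result answers Esteve's question and removes all restrictions on the domain, the point and the dimension.

\begin{theorem}\label{finite}
Let $A$ be any nonempty finite subset of $\partial\Omega$. There exists $u_0\in X_+\cap C_c^\infty(\Omega)$ such that $T(u_0)<\infty$ and $GBUS(u_0)=A$.
\end{theorem}

The second says that single-point GBU is the typical behavior. Throughout, $\nu$ is the \emph{inward} unit normal.

\begin{theorem}\label{generic}
The set $\{u_0\in X_+;\ T(u_0)<\infty\}$ has a dense subset, open in $X_+$, on which $GBUS(u_0)$ consists of one point $a$ and
$$\lim_{t\to T}(T-t)^{\frac1{p-2}}\|\nabla u(t)\|_\infty\in(0,\infty),\qquad
c\le|x-a|^{\frac2{p-2}}u_\nu(x,T)\le C$$
for $x\in\partial\Omega\setminus\{a\}$ near $a$. Here $a$ and $c,C>0$ depend on $u_0$.
\end{theorem}

Radial solutions in a ball blow up on the whole sphere. One may therefore ask whether Theorem \ref{finite} holds for every nonempty closed set $A$. It does not. For $h\in C^\infty(S^{n-1})$ let
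$$\Omega_h=\{s\omega;\ \omega\in S^{n-1},\ 0\le s<e^{h(\omega)}\}.$$

\begin{theorem}\label{dimzero}
There is a residual set of $h\in C^\infty(S^{n-1})$ such that, in $\Omega_h$, the GBU set of every blow-up solution of \eqref{pb} has lower box dimension zero, and hence Hausdorff dimension zero.
\end{theorem}

\begin{remark}
Theorem \ref{dimzero} applies in particular to some strictly convex domains arbitrarily close to a ball. Together with Theorem \ref{finite}, it leaves undecided only infinite sets of dimension zero in these domains. We do not know whether all GBU sets of a generic domain are finite.
\end{remark}

\section{General results}

The theorems above follow from a local description of the solution near a GBU point.

\begin{notation}
We write $\delta$ for the distance to $\partial\Omega$ and set
$$\beta=\frac1{p-1},\qquad\alpha=1+\beta,\qquad U(s)=\frac{\beta^\beta}{1-\beta}s^{1-\beta},\qquad U_b(s)=U(s+b)-U(b)\quad(b\ge0).$$
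Thus $-U''=U'^p$ and $U'(s)^{p-1}=\beta/s$. On $\partial\Omega\times(0,T)$ we put
$$m=\frac{u_\nu^{2-p}}{p-2},$$
so that $u_\nu=U'(b)$ if and only if $m=U(b)$. Given $a\in\partial\Omega$, we denote by $x'$ the orthogonal projection of $x-a$ on the tangent space at $a$, which we identify with $\R^{n-1}$.
\end{notation}

\begin{theorem}\label{expansion}
Let $u_0\in X_+$, $T<\infty$ and $a\in GBUS(u_0)$. There exist a number $\lambda_a\ge0$ and a nonnegative quadratic form $q_a$ such that
$$m(x,t)=q_a(x')+\lambda_a(T-t)+o\bigl(|x-a|^2+T-t\bigr)\qquad\text{as }\partial\Omega\ni x\to a,\ t\to T^-.$$
\end{theorem}

We call $a$ \emph{nondegenerate} if $\lambda_a>0$ and $q_a$ is positive definite.

\begin{theorem}\label{stable}
Suppose that $T(u_0)<\infty$ and that all points of $GBUS(u_0)$ are nondegenerate. Then they form a finite set $\{a_1,\dots,a_k\}$. For each small $\eta>0$, every $v_0\in X_+$ close enough to $u_0$ has the following properties: $|T(v_0)-T(u_0)|<\eta$; its GBU points are nondegenerate and lie in $\bigcup_iB(a_i,\eta)$; each of these balls contains at most one of them.
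\end{theorem}

The GBU points constructed in Theorems \ref{finite} and \ref{generic} are nondegenerate.

\begin{remark}
Near a GBU point, $u$ is close to the singular steady state $U$. The linearization at $U$ is a heat equation with a Bessel term, as in the one-dimensional analysis of \cite{MS}. Its bounded solutions are smooth up to the boundary, and we show that their boundary values describe $-m$. We then use improvement of flatness in the manner of \cite{Sa,DS}, and polynomial approximation in the manner of \cite{Ca}.

Finite blow-up sets, stability and genericity have well-known counterparts for the semilinear heat equation \cite{M,MZ,HV}. As in \cite{M,MZ}, our construction ends with a topological argument. For Theorem \ref{generic} we use a penalized minimization of the type found in \cite{BP}. For Theorem \ref{dimzero} we combine comparison with dilated solutions, used for gradient bounds in \cite{AS2}, with a counting argument reminiscent of \cite{Ma}.
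\end{remark}

Sections \ref{prelI} and \ref{prelII} contain the barriers and the linear theory. Theorems \ref{expansion} and \ref{stable} are proved in Sections \ref{secexp} and \ref{secstab}, and Theorems \ref{finite}--\ref{dimzero} in Section \ref{secmain}.

\section{Preliminary results I: boundary coordinates and barriers}\label{prelI}

\subsection{Known facts}
We use the following results.

\begin{itemize}
\item[(F1)] (See \cite{QS,SZ}.) The comparison principle holds, the flow is a contraction in $L^\infty$, and $T$ is lower semicontinuous on $X_+$. Moreover
$$\|\nabla u(t)\|_\infty\le\max\Bigl(\|\nabla u_0\|_\infty,\ \sup_{\partial\Omega\times(0,t]}u_\nu\Bigr).$$
In particular $u_0\le v_0$ implies $T(v_0)\le T(u_0)$.
\item[(F2)] (Local theory and \cite[Propositions 2.3, 2.4, Theorem 3.2]{SZ}.) There are $t_*,C>0$, depending only on $p$, $\Omega$ and a bound for $\|u_0\|_{C^1}$, such that $T>2t_*$, $|\nabla u|\le C$ for $t\le2t_*$, $|u_t|\le C$ for $t_*/2\le t<T$, and
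$$|\nabla u|\le C\delta^{-\beta},\qquad 0\le u\le C\delta^{1-\beta}\qquad\text{in }\Omega\times[0,T).$$
\item[(F3)] (\cite{SZ}; see also \cite{CS}.) A classical solution of the equation with $|u|\le M$ in $B_1\times(-1,0)$ satisfies $|\nabla u|\le C(n,p,M)$ in $B_{1/2}\times(-1/4,0)$.
\item[(F4)] (\cite[Theorem 1.1]{FPS}.) If $v\in C^2(\R^n_+)\cap C(\overline{\R^n_+})$ solves $-\Delta v=|\nabla v|^p$ and vanishes on $\{x_n=0\}$, then $v=0$ or $v=U_b(x_n)$ for some $b\ge0$.
\end{itemize}

A \emph{bounded family} is a set of solutions whose data are bounded in $C^1$, and whose domains are either fixed or of the form $\Omega_h$ with $h$ bounded in $C^{10}$. The constants in (F2) are uniform on such a family. So are all geometric constants below, and in compactness arguments the domain may vary within such a family.

If $u\le C\delta$ near $(a,T)$, then $a\notin GBUS(u_0)$. Indeed, by (F2), $u$ solves a linear equation with drift $O(1/\delta)$, and the interior gradient estimate in cylinders of radius $\delta/2$ bounds $\nabla u$. We use this fact freely.

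We write
$$\N[f]=f_t-\Delta f-|\nabla f|^p,\qquad\Lin_uw=w_t-\Delta w-p|\nabla u|^{p-2}\nabla u\cdot\nabla w.$$
If $\N[u]=0$, the convexity of $\xi\mapsto|\xi|^p$ gives
\begin{equation}\label{convex}
\Lin_u(Z-u)\ge\N[Z]\qquad\text{for every }Z\in C^{2,1}.
\end{equation}

\subsection{Coordinates}
To absorb the mean curvature, we fix $d\in C^\infty(\overline\Omega)$, positive in $\Omega$, such that near $\partial\Omega$
$$d=\delta+\mu\delta^2,\qquad\mu=-\frac{\Delta\delta}{2(2-\beta)}.$$
Then $|\nabla d|^2=1+4\mu d+O(d^2)$ and $\Delta d=\Delta\delta+2\mu+O(d)$. Since $\beta(p-2)=1-\beta$, we have $\beta(|\nabla d|^2-|\nabla d|^p)=-2(1-\beta)\mu d+O(d^2)$. Hence
\begin{equation}\label{defect}
\N[U_b(d)]=U'(d+b)\Bigl\{\beta\frac{|\nabla d|^2-|\nabla d|^p}{d+b}-\Delta d\Bigr\}=U'(d+b)\,O\Bigl(d+\frac b{d+b}\Bigr).
\end{equation}
In particular $\N[U(d)]$ is bounded in $\Omega$, and near $\partial\Omega$ it is $d^{1-\beta}$ times a smooth function.

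Near $a\in\partial\Omega$ we take $e_n=\nu(a)$ and use the coordinates $(x',y)$, where $y=d(x)$. The solution \emph{rescaled at $(a,\bar t)$ with scale $r$} is
$$\hat u(x',y,t)=r^{\beta-1}u(rx',ry,\bar t+r^2t).$$
It solves $\N[\hat u]=0$, where $\nabla$ and $\Delta$ always denote the Euclidean operators of the dilated domain. We write $D$ for derivatives with respect to $(x',y)$, and $U$ for $U(y)$. Let
$$Q_L=\{|x'|<L,\ 0<y<L,\ -L^2<t<0\}.$$
In $Q_L$, for small $r$ and $0\le b\le1$, \eqref{defect} gives
\begin{equation}\label{geom}
|\nabla y-e_n|\le Cr|(x',y)|,\qquad|\Delta y|\le Cr,\qquad|\N[U_b(y)]|\le C\frac{r^2+rb^{1-\beta}}{y+b}.
\end{equation}
A pair $(r,\eps)$ is \emph{$\gamma$-small} if $r,\ \eps,\ r^2/\eps\le\gamma$.

We also need interior estimates. Let $z=(\hat u-U)/\eps$, and let $W$ be a backward parabolic cylinder with top center at height $y$ and radius a small fixed multiple of $y$. Suppose $\hat u\le Cy^{1-\beta}$ in $W$. By (F3) and scaling, $|\nabla\hat u|\le Cy^{-\beta}$ in a smaller cylinder, with the corresponding H\"older bound. So $z$ solves a linear equation with drift $O(1/y)$ and source $-\N[U]/\eps$. Schauder estimates give, at the top center,
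\begin{equation}\label{interior}
y|Dz|+y^2|D^2z|\le C\bigl(\sup\nolimits_W|z|+y^{3-\beta}r^2/\eps\bigr),
\end{equation}
together with H\"older bounds for these derivatives and for $z_t$. The same holds, without the last term, for solutions of $\Lin_{\hat u}w=0$.

\subsection{Barriers}
For $K\ge0$ and a point $(x_0',t_0)$, set
$$\psi=K\bigl(|x'-x_0'|^2+t_0-t\bigr)-y,\qquad y_K=\frac1{4n(K+1)}.$$

\begin{lemma}\label{barrier}
Given $K,L,M$, there is $\gamma>0$ with the following property. If $(r,\eps)$ is $\gamma$-small and $0\le U(b)\le M\eps$, then
$$\pm\N[U_b(y)\pm\eps\psi]>0\qquad\text{for }|x'|,|x_0'|\le L,\ 0<y\le y_K.$$
\end{lemma}

\begin{proof}
We have $\psi_t-\Delta\psi=-(2n-1)K+O(r)$ and $\nabla y\cdot\nabla\psi=-1+O(r)$. Also $pU'(y+b)^{p-1}=\alpha/(y+b)$ and $U'(y+b)^{p-2}\le C/(y+b)$. Taylor's formula and \eqref{geom} give
$$\pm\frac{y+b}\eps\,\N[U_b\pm\eps\psi]\ge\alpha-(2n-1)K(y+b)-C(r+\eps+r^2/\eps).$$
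For small $\gamma$ we have $b\le y_K$, and the right side is at least $\beta-C\gamma>0$.
\end{proof}

The next lemma is a version of \cite[Theorem 1.4(i)]{FPS} that is uniform with respect to the solution.

\begin{lemma}\label{flat}
As $r\to0$, the solution rescaled at $(a,T)$ converges to $U$ uniformly in $Q_L$. The convergence is uniform over the solutions of a bounded family and their GBU points $a$.
\end{lemma}

\begin{proof}
Take any sequence of such rescalings with $r_j\to0$. By (F2), $0\le\hat u_j\le Cy^{1-\beta}$ and $\partial_t\hat u_j\to0$. A subsequence therefore converges, uniformly in every $Q_L$, to a stationary solution $v$ as in (F4).

If $v\ne U$, then $v\le U_{b_0}$ for some $b_0>0$. Take $K=1$ and $U(b)=\eps$. Fix $\eps$ so small that $b<b_0$, that $U_b(y_1)-\eps y_1>U_{b_0}(y_1)$, and that Lemma \ref{barrier} applies for large $j$. Let $|x_0'|<1$ and $-1<t_0<0$. For large $j$ we have $\hat u_j\le U_b+\eps\psi$ on the parabolic boundary of
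$$\{|x'-x_0'|<1,\ 0<y<y_1,\ t_0-1<t<t_0\},$$
and hence inside. Thus $\hat u_j(x_0',y,t_0)\le U'(b)y$. This is impossible, since the origin is a GBU point.
\end{proof}

\section{Preliminary results II: the linearized operator}\label{prelII}

The linearization of $\N$ at $U$ in the half-space is
$$\B=\partial_t-\Delta_{x'}-\partial_y^2-\frac\alpha y\partial_y.$$
With respect to the measure $y^\alpha dx'dy$, its heat kernel is the product of a Gauss kernel and a Bessel kernel:
$$G=c\,t^{-\frac{n+\alpha}2}\int_0^\pi\exp\Bigl(-\frac{|x'-\tilde x'|^2+y^2+\tilde y^2-2y\tilde y\cos\phi}{4t}\Bigr)\sin^\beta\!\phi\,d\phi.$$
It is symmetric, has mass one, and is even in $y$. Bounded solutions of the Cauchy problem in $\{y>0\}$ are unique without any boundary condition, because $y^{-\beta}+|x'|^2+y^2+Ct$ is a supersolution. They are therefore given by $G$.

We denote by $\mean fs$ the mean value of $|f|$ over $Q_s$ for the measure $y^\alpha dx'dy\,dt$.

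\begin{lemma}\label{approx}
(i) Let $0<\eta<1/4$ and let $z\in C^{2,1}(Q_1)$ satisfy $|z|\le1$. Suppose that $y|z_y|\le1$ and $|\B z|\le\eta$ in $Q_{7/8}\cap\{y\ge\eta\}$. Then there is a solution $v$ of $\B v=0$, smooth in $\overline Q_{1/2}$ and even in $y$, such that
$$\mean{z-v}{1/2}\le C\eta^\beta,\qquad\|v\|_{C^k(\overline Q_{1/2})}\le C_k\mean z1\quad\text{for all }k.$$
(ii) A bounded solution of $\B v=0$ in $Q_1$ extends smoothly to $\overline Q_{1/2}$, is even in $y$, and satisfies $\|v\|_{C^k(\overline Q_{1/2})}\le C_k\mean v1$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function, equal to $1$ in $Q_{3/4}$ and to $0$ in $Q_1\setminus Q_{7/8}$, and independent of $y$ for small $y$. Let $\zeta(y)$ vanish for $y\le\eta$ and equal $1$ for $y\ge2\eta$, with $|\zeta'|\le C/\eta$ and $|\zeta''|\le C/\eta^2$. Duhamel's formula gives
$$\chi\zeta z=G*\bigl(\chi\B(\zeta z)\bigr)+v,\qquad v=G*\bigl(\zeta z\,\B\chi-2D\chi\cdot D(\zeta z)\bigr).$$
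The source defining $v$ vanishes in $Q_{3/4}$. After an integration by parts, $v$ is the integral of $\zeta z$ against a kernel all of whose derivatives are bounded for $(x',y,t)\in\overline Q_{1/2}$. This proves the assertions on $v$.

Next, $|\chi\B(\zeta z)|\le\eta+C\eta^{-2}\mathbf 1_{\{\eta<y<2\eta\}}$, and the weighted integral of this function over $Q_1$ is at most $C\eta^{\alpha-1}=C\eta^\beta$. Since $G$ has mass one and $\mean{(1-\zeta)z}1\le C\eta$, (i) follows.

For (ii), interior estimates give $y|v_y|\le C$ in $Q_{7/8}$. Apply (i) to a multiple of $v$ and let $\eta\to0$.
\end{proof}

We fix once and for all
$$\sigma=(1-\beta)/8,\qquad\theta=\sigma\beta/2.$$
In degrees of polynomials, $t$ counts twice.

\begin{lemma}\label{campanato}
Let $0\le\kappa\le2$ and $0<\theta'\le2\theta$, with $\kappa+\theta'\notin\mathbb Z$. Let $z\in C^{2,1}(Q_1)$ satisfy $|z|\le s^\kappa$ in $Q_s$ for $s\le1$. Suppose that, for $s\le1/2$,
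\begin{equation}\label{hyp}
y|z_y|\le s^\kappa,\qquad|\B z|\le s^{\kappa-2+\sigma}\qquad\text{in }Q_s\cap\{y\ge s^{1+\sigma}\}.
\end{equation}
Then there is a polynomial $P$ of degree less than $\kappa+\theta'$, even in $y$ and with coefficients bounded by $C$, such that $\mean{z-P}s\le Cs^{\kappa+\theta'}$ for $s\le1$.
\end{lemma}

\begin{proof}
For small $s=2^{-i}$, apply Lemma \ref{approx}(i) to $s^{-\kappa}z(sx',sy,s^2t)$ with $\eta=s^\sigma$. This gives solutions $v_i$ in $Q_{s/2}$ with $\mean{z-v_i}{s/2}\le Cs^{\kappa+\theta'}$. By Lemma \ref{approx}(ii), the derivatives of parabolic order $k$ of $v_{i+1}-v_i$ are bounded by $C_ks^{\kappa+\theta'-k}$ in $Q_{s/8}$.

Let $P_i$ be the Taylor polynomial of $v_i$ at the origin, of degree $\lfloor\kappa+\theta'\rfloor$. Summing these bounds over the later scales shows that $P_i\to P$ and $|P_i-P|\le Cs^{\kappa+\theta'}$ in $Q_s$. Summing the Taylor remainders over the earlier scales gives $|v_i-P_i|\le Cs^{\kappa+\theta'}$ in $Q_{s/8}$. The conclusion follows.
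\end{proof}

\section{Proof of Theorem \ref{expansion}}\label{secexp}

\subsection{Passage to the linear problem}
Convergence \emph{inside} $Q_L$ means uniform convergence in $Q_{L'}\cap\{y\ge\eta\}$ for all $L'<L$ and $\eta>0$. The next lemma transfers it across the boundary layer.

\begin{lemma}\label{layer}
Let $\hat u_j$ be solutions rescaled with scales $r_j$, classical up to $\{y=0\}$ for $t<0$. Suppose that $r_j,\ \eps_j,\ r_j^2/\eps_j\to0$, and put $z_j=(\hat u_j-U)/\eps_j$.

(i) Suppose that $z_j\ge-M$ in $Q_L$ and $z_j\ge v-o(1)$ inside $Q_L$, where $v\in C(\overline Q_L)$. Then $v\le0$ on $\{y=0\}$.

(ii) Suppose that $|z_j|\le M$ in $Q_L$. Then a subsequence converges inside $Q_L$ to a solution of $\B v=0$. For $L'<L$ we have, uniformly,
$$|z_j|\le|v|+o(1)\ \text{ in }Q_{L'},\qquad\hat m_j/\eps_j\to-v(x',0,t)\ \text{ for }|x'|\le L',\ -L'^2\le t<0,$$
where $\hat m_j$ is the function $m$ of $\hat u_j$. If $t=0$ is the blow-up time and $x_j'$ are GBU points with $x_j'\to x'$, $|x'|<L$, then $v(x',0,0)=0$.

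(iii) Suppose that $\hat u_j\to U$ uniformly in $Q_L$. Let $\Lin_{\hat u_j}w_j=0$, $|w_j|\le M$, and $w_j=0$ on $\{y=0\}$. Then a subsequence converges inside $Q_L$ to a solution of $\B v=0$, and $|w_j|\le|v|+o(1)$ uniformly in $Q_{L'}$.
\end{lemma}

\begin{proof}
In (ii) and (iii), convergence to a solution of $\B v=0$ follows from \eqref{geom} and \eqref{interior}. By Lemma \ref{approx}(ii), $v$ is smooth up to $\{y=0\}$ and $\{t=0\}$. In all cases we may assume $|v|\le M$.

Fix $\eta\in(0,1)$. For $|x_0'|\le L'$ and $-L'^2\le t_0<0$, let $v_0=v(x_0',0,t_0)$ and consider the box
$$\{|x'-x_0'|<s,\ 0<y<y_0,\ t_0-s^2<t<t_0\}.$$
Choose $s$, independent of $(x_0',t_0)$, so small that for $y_0\le s$ these boxes lie in a fixed $Q_{L''}$ with $L''<L$, and $|v-v_0|\le\eta$ in them. Then take $K=(2M+1)/s^2$ and $y_0=\min(s,\eta,y_K)$.

We have $\psi\ge-\eta$ in the box. On the \emph{sides} $\{|x'-x_0'|=s\}\cup\{t=t_0-s^2\}$ we have $\psi\ge2M$, and on the \emph{axis} $\{x'=x_0',\ t=t_0\}$ we have $\psi=-y$. The \emph{top} is $\{y=y_0\}$. We take $j$ large, uniformly in $(x_0',t_0)$, and drop the index.

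(i) The function $Z=U+\eps(v_0-3\eta-\psi)$ is a strict subsolution by Lemma \ref{barrier}, and $Z\le\hat u$ on the top and the sides. The minimum of $\hat u-Z$ cannot be attained on $\{y=0\}$, because $\partial_y(\hat u-Z)=-\infty$ there. So $Z\le\hat u$ in the closed box, and
\begin{equation}\label{low}
z\ge v_0-3\eta\qquad\text{on the axis.}
\end{equation}
Since $z=0$ at $y=0$, we get $v_0\le3\eta$. As $\eta$ is arbitrary, (i) follows.

(ii) Now $v_0\le0$, and $|z-v_0|\le2\eta$ on the top. Comparison with $U+\eps(3\eta+\psi)$ gives $z\le3\eta$ on the axis. With \eqref{low}, this proves $|z_j|\le|v|+o(1)$.

To estimate $\hat m$, note that $U-U(b)\le U_b\le U$. Also $U_b(y_0)=U(y_0)-U(b)+o(\eps)$ when $U(b)=O(\eps)$, because then $b=o(\eps)$. If $U(b)=\eps(4\eta-v_0)$, it follows that $U_b-\eps\psi\le\hat u$ on the parabolic boundary, and hence in the box. Therefore $\hat u_\nu(x_0',t_0)\ge U'(b)$, that is, $\hat m\le\eps(4\eta-v_0)$.

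If $v_0<-4\eta$ and $U(b)=\eps(-v_0-4\eta)$, then likewise $\hat u\le U_b+\eps\psi$. So $\hat u\le U'(b)y$ on the axis, and $\hat m\ge\eps(-v_0-4\eta)$. This last inequality is trivial if $v_0\ge-4\eta$, so the limit of $\hat m_j/\eps_j$ is established. If $v(x',0,0)<0$, the same bound gives $\hat u_j\le C_jy$ in a neighborhood of $(x',0,0)$ that does not depend on $j$. This excludes GBU points there.

(iii) We are free to choose $\eps_j\to0$ with $r_j^2+\sup|\hat u_j-U|=o(\eps_j)$. The function
$$W=(U+\eps\psi-\hat u)/\eps=\psi+o(1)$$
satisfies $\Lin_{\hat u}W>0$, by \eqref{convex} and Lemma \ref{barrier}. It is nonnegative on $\{y=0\}$. The maximum principle gives $|w|\le|v_0|+4\eta+W$ in the box. Evaluating on the axis completes the proof.
\end{proof}

\begin{lemma}\label{onestep}
There are $\gamma_0,C_0>0$ and $s_0\in(0,1/2)$ with the following properties. Let $(r,\eps)$ be $\gamma_0$-small, let $|\hat u-U|\le\eps$ in $Q_1$, and put $z=(\hat u-U)/\eps$.

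(i) Let $f=z$, or let $f$ solve $\Lin_{\hat u}f=0$ with $|f|\le1$ in $Q_1$ and $f=0$ on $\{y=0\}$. Then $\sup_{Q_{1/2}}|f|\le\frac18+C_0\mean f1$.

(ii) If $\hat u$ is rescaled at $(a,T)$ with $a$ a GBU point, then $|z|\le s_0^{2-\theta}$ in $Q_{s_0}$.
\end{lemma}

\begin{proof}
If no $\gamma_0$ works, we obtain a sequence to which Lemma \ref{layer} applies, with a limit $v$ satisfying $|v|\le1$. In (i), Lemma \ref{approx}(ii) gives $\sup_{Q_{1/2}}|v|\le C_0\mean v1$. Since $\mean{f_j}1\to\mean v1$ by dominated convergence, we reach a contradiction.

In (ii), $v(0)=0$, $v\le0$ on $\{y=0\}$, and $v$ is even in $y$. Thus $Dv(0)=0$, and $|v|\le Cs^2$ in $Q_s$ for $s\le1/2$. We get a contradiction if $s_0$ was chosen with $Cs_0^\theta\le1/2$.
\end{proof}

\subsection{Expansions at a GBU point}

\begin{proposition}\label{local}
There are $\gamma_1,C>0$ with the following properties. Let $\hat u$ be rescaled at $(a,T)$, with $a$ a GBU point. Let $(r,\eps)$ be $\gamma_1$-small, let $|\hat u-U|\le\eps$ in $Q_1$, and put $z=(\hat u-U)/\eps$.

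(i) There is a polynomial $P=-q(x')+\lambda t+cy^2$, with $q$ a quadratic form and coefficients bounded by $C$, such that for $s\le1$
$$\sup\nolimits_{Q_s}|z|\le Cs^2,\qquad\mean{z-P}s\le Cs^{2+\theta}.$$

(ii) Let $\Lin_{\hat u}w=0$ and $|w|\le1$ in $Q_1$, with $w=0$ on $\{y=0\}$. There is a number $\ell$ such that $\mean{w-\ell}s\le Cs^\theta$. If $\ell=0$, there is $\ell'\in\R^{n-1}$, $|\ell'|\le C$, such that
$$\sup\nolimits_{Q_s}|w|\le Cs,\qquad\mean{w-\ell'\cdot x'}s\le Cs^{1+\theta}.$$
\end{proposition}

\begin{proof}
\textit{Step 1: Almost quadratic decay.} Let $\kappa=2-\theta$. After one application of Lemma \ref{onestep}(ii), we can rescale with the pair $(rs_0,\eps s_0^{\kappa-1+\beta})$. This pair is again $\gamma_0$-small, because $1-\beta<\kappa<3-\beta$. Iterating, we get $|z|\le Cs^\kappa$ in $Q_s$.

\textit{Step 2: The polynomial.} Consider a point of $Q_s$, $s\le1/2$, with $y\ge s^{1+\sigma}$. Since $s^\kappa\le y^{1-\beta}$, estimate \eqref{interior} applies and gives $y|Dz|+y^2|D^2z|\le Cs^\kappa$. In the equation for $z$ we expand $|\nabla\hat u|^p$ around $\nabla U$. The terms that distinguish it from $\B z=0$ come from the coordinates, from $\N[U]$, and from the quadratic remainder. By \eqref{defect} and \eqref{geom} they satisfy
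$$|\B z|\le C\bigl(s^{1+\kappa}y^{-2}+y^{1-\beta}+y^{\beta-1}|Dz|^2\bigr)
\le Cs^{\kappa-2}\bigl(s^{1-2\sigma}+s^{1-\beta}+s^{\kappa-1+\beta-3\sigma}\bigr).$$
The three exponents in the last bracket are at least $\sigma$. So Lemma \ref{campanato} applies with $\theta'=2\theta$, and gives $P$ of degree at most $2$ with $\mean{z-P}s\le Cs^{2+\theta}$. Since $\mean zs\le Cs^\kappa$, $P$ has no terms of degree $0$ or $1$. Being even in $y$, it has the stated form.

\textit{Step 3: From means to suprema.} We now have $\mean zs\le As^2$, with $A$ independent of $\gamma_1\le\gamma_0$. Put $N=\max(1,8C_0A)$ and require $\gamma_1\le\gamma_0/N$. Suppose $|z|\le Ns^2$ in $Q_s$. Lemma \ref{onestep}(i), with the pair $(rs,N\eps s^{1+\beta})$, gives
$$|z|\le(N/8+C_0A)s^2\le N(s/2)^2\qquad\text{in }Q_{s/2}.$$
By induction, (i) is proved.

\textit{Step 4: Proof of (ii).} Suppose that $|w|\le Cs^\kappa$ in $Q_s$ for all $s$, with some $\kappa\in[0,1]$. At the points considered in Step 2, (i) and \eqref{interior} give $|D(\hat u-U)|\le Cs^2/y$. Hence
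$$|\B w|\le C\bigl(s^{1+\kappa}y^{-2}+s^{2+\kappa}y^{\beta-3}\bigr)\le Cs^{\kappa-2+\sigma},$$
and \eqref{hyp} holds up to a constant. Taking $\kappa=0$ in Lemma \ref{campanato} yields $\ell$.

Let $\ell=0$. If $\kappa+\theta'<1$, the polynomial in Lemma \ref{campanato} is zero, so $\mean ws\le Cs^{\kappa+\theta'}$. The induction of Step 3 turns this into $|w|\le Cs^{\kappa+\theta'}$ in $Q_s$. After finitely many steps we reach $\kappa=1-\theta$. Lemma \ref{campanato} with $\theta'=2\theta$ then yields $\ell'$, and one more use of Step 3 gives $|w|\le Cs$.
\end{proof}

The constants in Proposition \ref{local} are uniform, so its estimates pass to the limit. Thus, if a sequence of functions $z$ or $w$ converges inside $Q_1$ to a smooth function, then $P$, $\ell$ and $\ell'$ converge to the corresponding Taylor coefficients of the limit.

\begin{proof}[Proof of Theorem \ref{expansion}]
By Lemma \ref{flat}, Proposition \ref{local} applies with $\eps=\gamma_1$ and every small $r$. Return to the original variables, and center $Q_s$ at $(a,T)$. We obtain $P_a=-q_a(x')+\lambda_a(t-T)+c_ay^2$ such that, for small $s$,
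\begin{equation}\label{unif}
\sup\nolimits_{Q_s}|u-U(d)|\le Cs^2,\qquad\mean{u-U(d)-P_a}s\le Cs^{2+\theta}.
\end{equation}
The constant $C$ and the range of $s$ are uniform in a bounded family.

Rescale with $r\to0$ and $\eps=r^{1+\beta}$. Then $z$ is bounded in $Q_2$ and converges inside $Q_2$ to $P_a$, and $\hat m/\eps=m/r^2$. Lemma \ref{layer} gives the expansion of $m$ and the signs of $q_a$ and $\lambda_a$.
\end{proof}

\section{Proof of Theorem \ref{stable}}\label{secstab}

\begin{lemma}\label{isolated}
Let $u_j,a_j,r_j,\eps_j$ satisfy the assumptions of Proposition \ref{local}. Suppose that the forms $q_j$ converge to a positive definite form $q$. Then there is no sequence of GBU points $b_j\ne a_j$ of $u_j$ with $|b_j-a_j|=o(r_j)$.
\end{lemma}

\begin{proof}
Otherwise let $s_j\to0$ be the length of the rescaled tangential coordinate of $b_j$. Rescale with the pair $(r_js_j,\eps_js_j^{1+\beta})$. By Proposition \ref{local}(i), the new functions $z$ are bounded in $Q_2$, and a subsequence converges inside $Q_2$ to $\lim P_j$. The points $b_j$ now lie on $\{|x'|=1\}$. Lemma \ref{layer}(ii) gives $q(e)=0$ for some unit vector $e$, a contradiction.
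\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Lemma \ref{isolated}, for a constant sequence, shows that each GBU point is isolated. Hence there are finitely many. Let $u_{0,j}\to u_0$ in $X_+$, with solutions $u_j$ and existence times $T_j$.

\textit{Step 1: $T_j\to T$.} By (F1) it suffices to exclude $T_j\ge T+\eta$ along a subsequence. Let $a\in GBUS(u_0)$, and choose $r_j\to0$ with $\|u_{0,j}-u_0\|_\infty=o(r_j^2)$. Rescale $u_j$ at $(a,T+r_j^2)$, with $\eps_j=r_j^{1+\beta}$. By \eqref{unif}, the contraction property and the bound on $\partial_tu_j$, the functions $z_j$ are bounded in $Q_2$.

Their limit $v$ is smooth and satisfies $v(0,0,t)=\lambda_a(t+1)$ for $t<-1$. Since $\lambda_a>0$, we get $v(0,0,t)>0$ for $t$ slightly larger than $-1$. This contradicts Lemma \ref{layer}(i).

\textit{Step 2: The GBU points.} Let $b_j\in GBUS(u_{0,j})$ and $b_j\to b$. The estimates \eqref{unif} for $u_j$ at $(b_j,T_j)$ are uniform, so they pass to the limit. The first shows that $b\in GBUS(u_0)$. The second shows that the polynomials of $u_j$ at $b_j$ converge to $P_b$. So $b_j$ is nondegenerate for large $j$. By Lemma \ref{isolated} with a fixed scale, two sequences of distinct GBU points cannot have the same limit. This proves the theorem.
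\end{proof}

\section{Proof of Theorems \ref{finite}, \ref{generic} and \ref{dimzero}}\label{secmain}

\subsection{Proof of Theorem \ref{finite}}
Let $A=\{a_1,\dots,a_k\}$.

\textit{Step 1: A family of data.} Take a nonzero $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$. Let $V$ be the bounded solution of $\B V=0$ with initial value $\chi(y)e^{-(|x'|^2+y^2)/4}$. The formula for $G$ gives
$$V(x',0,t)=H(t)e^{-\frac{|x'|^2}{4(1+t)}},\qquad
H(t)=c(1+t)^{-\frac{n-1}2}t^{-\frac{1+\alpha}2}\int_1^2\chi(y)e^{-\frac{y^2}4-\frac{y^2}{4t}}y^\alpha dy.$$
Thus $H'>0$ on $(0,2\tau_*]$ for some small $\tau_*$. Normalize $\chi$ so that $H(\tau_*)=1$.

Let $\Pi$ be the compact convex set of parameters $(c_i,\xi_i)_{1\le i\le k}$, where $c_i\ge0$, $\sum c_i=1$, and $\xi_i$ is tangent to $\partial\Omega$ at $a_i$ with $|\xi_i|\le1$. Fix a smooth function $\Theta$ with $0\le\Theta(s)\le s_+$ and $\Theta(s)=s$ for $s\ge1$. For small $\rho>0$ define
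$$g=-1+\chi(d/\rho)\sum_i(1+c_i)\exp\Bigl(-\frac{|x-a_i-\rho\xi_i|^2}{4\rho^2}\Bigr),\qquad u_0=\rho^2\Theta\bigl(\rho^{-2}U(d)+g\bigr).$$
Then $0\le u_0\in C_c^\infty(\Omega)$, $u_0$ depends continuously on the parameters, and $|u_0-U(d)|\le C\rho^2$. Since $\N[U(d)]$ is bounded, comparison gives
\begin{equation}\label{global}
|u-U(d)|\le C(\rho^2+t)\qquad\text{in }\Omega\times[0,T).
\end{equation}

\textit{Step 2: Short times.} Rescale at any boundary point and at time $0$, with $r=\rho$ and $\eps=\rho^{1+\beta}$. By \eqref{global}, $z$ is bounded for bounded rescaled times. On $\{y\ge\eta\}$ we have $z(\cdot,0)=g$ for small $\rho$.

In a small ball around a point $X_0$ of this set, compare $\hat u$ with
$$U+\eps\bigl(g(X_0)\pm(\eta'+K|X-X_0|^2+K't)\bigr),\qquad X=(x',y).$$
Given $\eta'>0$, these are barriers if $K$ and then $K'$ are large. It follows that $z(\cdot,t)\to g$ as $t\to0$, locally uniformly in $\{y>0\}$, and uniformly in small $\rho$, the parameters and the boundary point.

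In particular there is $\tau_0\in(0,\tau_*)$ such that $z\le-3/4$ on $\{y=1/(4n)\}$ for $t\le\tau_0$, as long as the solution exists. Let $U(b)=\eps/2$. By Lemma \ref{barrier} with $K=0$, the function $U_b(y)-\eps y$ is a supersolution in the whole collar $\{0<y<1/(4n)\}$. It is nonnegative and at least $U-5\eps/8$, while $\hat u(\cdot,0)\le(U-\eps)_+$ in the collar. Hence it dominates $\hat u$ there for $t\le\tau_0$. By (F1), $T>\tau_0\rho^2$.

\textit{Step 3: Blow-up.} Consider any sequence $\rho_j\to0$, with parameters converging to $(c_i,\xi_i)_i$ and $\min(T_j/\rho_j^2,2\tau_*)\to\tau$. By Step 2 and uniqueness for $\B$, the functions $z_j$ centered at $a_i$ converge, for $0<t<\tau$, to
$$v_i=-1+(1+c_i)V(x'-\xi_i,y,t).$$
Lemma \ref{layer}(i) gives $(1+c_i)H(\tau)\le1$ for all $i$. Hence $\tau\le\tau_*$, and $T_j/\rho_j^2\to\tau$.

Let $b_j$ be a GBU point of $u_j$. If $\operatorname{dist}(b_j,A)/\rho_j\to\infty$ along a subsequence, the functions $z_j$ centered at $b_j$ converge to $-1$, contrary to Lemma \ref{layer}(ii). So, along a subsequence, $b_j$ stays within $O(\rho_j)$ of some $a_i$, and $v_i(\cdot,0,\tau)$ vanishes at the limit of its rescaled position. This forces
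$$b_j=a_i+\rho_j\xi_i+o(\rho_j),\qquad(1+c_i)H(\tau)=1,\qquad c_i=\max_lc_l\ge1/k.$$
By \eqref{global}, Proposition \ref{local} applies at $(b_j,T_j)$ with $r=\sqrt{\tau_0}\rho_j$ and $\eps=C\rho_j^{1+\beta}$. The polynomials converge to a positive multiple of the Taylor polynomial of $v_i$ at $(\xi_i,0,\tau)$. For the latter,
$$q(x')=\frac{|x'|^2}{4(1+\tau)},\qquad\lambda=\frac{H'(\tau)}{H(\tau)}>0.$$
So $b_j$ is nondegenerate for large $j$. By Lemma \ref{isolated} it is the only GBU point near $a_i$.

Since the sequence was arbitrary, we can fix $\rho$ so small that the following holds for all parameters in $\Pi$. The time $T$ is finite and all GBU points are nondegenerate. Each of them lies in a ball $B(a_i,2\rho)$ with $c_i>0$, and is the only one in that ball. Its rescaled tangential coordinate $X_i$ satisfies $|X_i-\xi_i|\le1$.

\textit{Step 4: Choice of the parameters.} Let $E_i\subset\Pi$ be the set of parameters for which $B(a_i,2\rho)$ contains a GBU point. The sets $E_i$ cover $\Pi$, and $E_i$ contains the parameters with $c_i=1$. By Theorem \ref{stable}, $E_i$ is closed and $X_i$ is continuous on it. Extend $\xi_i-X_i$ from $E_i$ to a continuous map $F_i$ from $\Pi$ to the closed unit ball of the tangent space, and put $\mu_i=\operatorname{dist}(\cdot,E_i)$. By Brouwer's theorem, the map
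$$(c_i,\xi_i)_i\longmapsto\Bigl(\frac{c_i+\mu_i}{1+\sum_l\mu_l},\ F_i\Bigr)_i$$
has a fixed point in $\Pi$. At this point $\mu_i=c_i\sum_l\mu_l$ for all $i$. The point belongs to some $E_i$, and for that index $\mu_i=0$ and $c_i>0$. Hence all $\mu_l$ vanish, and the point belongs to every $E_l$. Finally, $\xi_l=F_l=\xi_l-X_l$ gives $X_l=0$ for all $l$. Therefore $GBUS(u_0)=A$. \qed

\subsection{Proof of Theorem \ref{generic}}
Let $a$ be a GBU point of $u$, and let $w$ solve $\Lin_uw=0$ in $\Omega\times(t_1,T)$ with zero boundary values. Proposition \ref{local}(ii), read in the original variables, defines $\ell_a(w)$, and also $\ell_a'(w)$ when $\ell_a(w)=0$. These maps are linear, and they are continuous for the supremum norm on any $\Omega\times(t_2,T)$.

For $f\in C_c^\infty(\{y>0\})$ and small $R$, let $w_f^R$ be the solution with value $f(x'/R,y/R)$ at time $T-R^2$, in the coordinates centered at $a$. As $R\to0$, Lemma \ref{flat} and interior estimates show that $w_f^R(Rx',Ry,T+R^2t)$ converges inside $Q_1$ to the bounded solution $v_f$ of $\B v_f=0$, $v_f(\cdot,-1)=f$. By the observation following Proposition \ref{local},
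\begin{equation}\label{ell}
\ell_a(w_f^R)\to v_f(0),
\end{equation}
uniformly in a bounded family. Fix a nonzero $f_0\ge0$ that is radial in $x'$ and supported in $\{|x'|<1,\ \frac12<y<\frac32\}$. Then $v_{f_0}(0)>0$.

Let $\HH=H^s(\Omega)\cap H_0^1(\Omega)$, with $s>1+n/2$. This Hilbert space is compactly and densely embedded in $\{v\in C^1(\overline\Omega);\ v|_{\partial\Omega}=0\}$. For $\varphi\in\HH$, let $w^\varphi$ solve the linearized problem with $w^\varphi(0)=\varphi$. We write $\ell_a(\varphi)$ and $\ell_a'(\varphi)$ for $\ell_a(w^\varphi)$ and $\ell_a'(w^\varphi)$.

\begin{lemma}\label{control}
The functional $\ell_a$ is nonzero on $\HH$. If $b\ne a$ is another GBU point, then $\ell_a$ and $\ell_b$ are linearly independent on $\HH$. For each $e\in\R^{n-1}\setminus\{0\}$ there is $\varphi\in\HH$ with $\ell_a(\varphi)=0$ and $\ell_a'(\varphi)\cdot e\ne0$.
\end{lemma}

\begin{proof}
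For $t_1<T$, the functions $w^\varphi(t_1)$ are dense in $L^2(\Omega)$. Indeed, let $\zeta_1$ be orthogonal to all of them, and put $F=p|\nabla u|^{p-2}\nabla u$. The solution of the adjoint Dirichlet problem
$$-\zeta_t-\Delta\zeta+\operatorname{div}(F\zeta)=0,\qquad\zeta(t_1)=\zeta_1,$$
then vanishes at $t=0$. Since $F$ is bounded for $t\le t_1$, we have $\|\zeta_t+\Delta\zeta\|_{H^{-1}}\le C\|\zeta\|_{L^2}$.

We use the backward uniqueness theorem of \cite{BT}. It states that if $\mathcal A$ is positive and self-adjoint on a Hilbert space, $\zeta'$ and $\mathcal A\zeta$ are square integrable in time, $\|\zeta'+\mathcal A\zeta\|\le C\|\mathcal A^{1/2}\zeta\|$, and $\zeta$ vanishes at the final time, then $\zeta\equiv0$. Applied in $H^{-1}(\Omega)$ after reversing time, it gives $\zeta_1=0$.

By parabolic smoothing, each $w_f^R$ is therefore a uniform limit of functions $w^\varphi$ on $\Omega\times(T-R^2/2,T)$. So it suffices to check the assertions on linear combinations of such functions. (For the last assertion, correct the approximations by small multiples of a fixed $\varphi$ with $\ell_a(\varphi)=1$.)

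The first assertion follows from \eqref{ell}. Rescaled at $b$, the function $w_{f_0}^R$ tends to zero, so $\ell_b(w_{f_0}^R)\to0$. Exchanging the roles of $a$ and $b$ gives the second assertion.

For the third, let $f=(e\cdot x')f_0$. The formula for $G$ shows that $v_f(0)=0$ and that $\nabla_{x'}v_f(0)$ is a positive multiple of $e$. Choose $c_R$ so that $w=w_f^R-c_Rw_{f_0}^R$ satisfies $\ell_a(w)=0$. Then $c_R\to0$ and $R\,\ell_a'(w)\to\nabla_{x'}v_f(0)$.
\end{proof}

Let $\mathcal G$ be the set of data with exactly one GBU point, that point being nondegenerate. It is open by Theorem \ref{stable}. For these data, Theorem \ref{expansion} gives the tangential profile and
$$\max_{\partial\Omega}u_\nu(t)\sim\bigl((p-2)\lambda_a(T-t)\bigr)^{-1/(p-2)}.$$
By (F1), $\|\nabla u(t)\|_\infty$ has the same asymptotics. It remains to prove density.

\textit{Step 1: A minimization.} Let $T(v_0)<\infty$. By approximating $v_0+\eta d$, we find $\phi\in\HH$ arbitrarily close to $v_0$ in $C^1$, with $\phi\ge v_0+\eta d/2$. Then $T(\phi)<\infty$, and a small closed ball of $\HH$ centered at $\phi$ lies in $X_+$.

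On this ball, minimize $\|v-\phi\|_\HH^2+\kappa T(v)$, where $\kappa>0$. A minimizer $u_0$ exists, by the compact embedding and the lower semicontinuity of $T$. It satisfies $T=T(u_0)<\infty$ and $\|u_0-\phi\|_\HH^2\le\kappa T(\phi)$. For small $\kappa$ it is thus an interior point, as close to $\phi$ as we wish. Minimality gives a linear functional $\Lambda$ on $\HH$ such that
\begin{equation}\label{prox}
T(u_0+\varphi)\ge T-\Lambda(\varphi)-\kappa^{-1}\|\varphi\|_\HH^2\qquad\text{for small }\varphi.
\end{equation}
We show that $u_0\in\mathcal G$.

\textit{Step 2: Two inequalities.} Let $a\in GBUS(u_0)$, $\varphi\in\HH$ and $\tau>0$. By \eqref{convex}, $u+sw^\varphi$ is a subsolution. So it lies below the solution $u^s$ with data $u_0+s\varphi$, as long as both exist.

Suppose that $T(u_0+r^2\varphi)\ge T-\tau r^2$ for small $r$. Rescale $u^{r^2}$ at $(a,T-\tau r^2)$, with $\eps=r^{1+\beta}$. By \eqref{unif}, $z$ is bounded below by functions that are bounded in each $Q_L$ and converge inside it to $P_a+\ell_a(\varphi)$, shifted in time. Lemma \ref{layer}(i) gives
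\begin{equation}\label{first}
\ell_a(\varphi)\le\lambda_a\tau.
\end{equation}

Suppose instead that $\ell_a(\varphi)=0$ and $T(u_0+r\varphi)\ge T-\tau r^2$ for small $r$. By Proposition \ref{local}(ii), $w^\varphi/r$ is bounded in each $Q_L$ after rescaling, and converges inside it to $\ell_a'(\varphi)\cdot x'$. The same argument, applied to $u^r$, gives
\begin{equation}\label{second}
\ell_a'(\varphi)\cdot x'\le q_a(x')+\lambda_a\tau\qquad\text{for all }x'\in\R^{n-1}.
\end{equation}

\textit{Step 3: Conclusion.} By \eqref{prox}, inequality \eqref{first} holds whenever $\tau>\max(\Lambda(\varphi),0)$. Since $\ell_a\ne0$, this implies $\lambda_a>0$. It also implies that $\ell_a$ vanishes on $\ker\Lambda$, so $\ell_a$ is a nonzero multiple of $\Lambda$. This is true at every GBU point, and Lemma \ref{control} shows that there is only one.

If $\ell_a(\varphi)=0$, then $\Lambda(\varphi)=0$, and \eqref{prox} gives \eqref{second} for some $\tau$. Suppose $q_a(e)=0$ with $e\ne0$. Taking $x'=se$ and $s\to\pm\infty$, we get $\ell_a'(\varphi)\cdot e=0$ for all such $\varphi$. This contradicts Lemma \ref{control}. Hence $q_a$ is positive definite. \qed

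\subsection{Proof of Theorem \ref{dimzero}}
For $j\ge1$, let $Z_j$ be the set of smooth $h$ with $\|h\|_{C^{10}}\le j$ for which some solution in $\Omega_h$ has the following properties: $\|u_0\|_{C^1}\le j$; $T\le j$; for every $r<1/j$, the radial projection of its GBU set on $S^{n-1}$ contains at least $r^{-1/j}$ points at mutual distances at least $10r$.

If some GBU set in $\Omega_h$ has positive lower box dimension, then $h\in\bigcup_jZ_j$. So it suffices to prove that each $Z_j$ is nowhere dense. Suppose not. Then there are $h_0$ and $k$ such that $h_0+g\in\overline{Z_j}$ for all smooth $g$ that are small in $C^k$.

The solutions attached to $Z_j$ form a bounded family. We extend them by zero outside their domains and after their blow-up times. We shall fix $R$ small and then take $r$ small. The constants $c,C$ may depend on $j$ and $k$, but not on $R$ or $r$.

\textit{Step 1: Two solutions that nearly agree.} Let $(\omega_i)_{i\in I}$ be a maximal $r$-separated subset of $S^{n-1}$, so that $|I|\le Cr^{1-n}$. Choose $0\le\phi_i\le1$, equal to $1$ on $B(\omega_i,r)$ and supported in $B(\omega_i,2r)$, with $\|\phi_i\|_{C^k}\le Cr^{-k}$. Put
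$$\eta_0=r^{k+n},\qquad\eta_1=\eta_0^{1/(1-\beta)},\qquad K=2|I|,\qquad N=\lceil r^{-1/j}\rceil.$$
For $\mathbf c\in\{1,\dots,K\}^I$, the function $g_{\mathbf c}=\eta_0\sum c_i\phi_i$ satisfies $\|g_{\mathbf c}\|_{C^k}\le Cr$. So we can choose $h_{\mathbf c}\in Z_j$ with $\|h_{\mathbf c}-h_0-g_{\mathbf c}\|_\infty\le\eta_1$, and a corresponding solution $u_{\mathbf c}$. There is a set $S_{\mathbf c}\subset I$ of $N$ indices such that the $\phi_i$, $i\in S_{\mathbf c}$, have disjoint supports, and each of these balls $B(\omega_i,r)$ contains the direction of a GBU point of $u_{\mathbf c}$.

Let $\kappa=1/(2nj)$, and fix an integer $J\ge(k+n)/\kappa$. With $t_*$ from (F2), put $t_l=\frac{t_*}2(1+l/J)$ for $0\le l\le J$. Consider two finite grids in a fixed large ball:
\begin{itemize}
\item a grid of spatial mesh $r^\kappa$, at the times $t_1,\dots,t_J$;
\item a grid of spatial mesh $R/(10n)$ and time step $R^2/10$, for $0<t<j$.
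\end{itemize}
The \emph{label} of $\mathbf c$ consists of $S_{\mathbf c}$, the numbers $(c_i)_{i\notin S_{\mathbf c}}$, and the blow-up time and grid values of $u_{\mathbf c}$ rounded down to multiples of $\eta_0$.

For fixed $R$ and small $r$, the rounded data take at most $\exp(Cr^{-n\kappa}|\log r|)=e^{o(N)}$ values. Hence the number of labels is at most
$$|I|^NK^{|I|-N}e^{o(N)}=K^{|I|}2^{-N}e^{o(N)}<K^{|I|}.$$
So two vectors $\mathbf c\ne\mathbf c'$ have the same label. Denote the corresponding objects by $h,\Omega,u,T$ and $h',\Omega',u',T'$. Exchanging them if necessary, we may assume that $\max_i|c_i-c_i'|=c_{i_0}-c_{i_0}'$, where $i_0\in S_{\mathbf c}$. Put $\eta=\eta_0(c_{i_0}-c_{i_0}')+2\eta_1$. Then $\eta_0\le\eta\le Cr$, and there is $a\in GBUS(u(0))$ such that
\begin{equation}\label{touch}
|h-h'|\le\eta,\qquad(h-h')(a/|a|)\ge\eta-4\eta_1.
\end{equation}
Moreover $|T-T'|\le\eta$, and $|u-u'|\le\eta$ on both grids.

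\textit{Step 2: $\|u(t_*)-u'(t_*)\|_\infty\le C\eta$.} Let $e_l=\|u(t_l)-u'(t_l)\|_\infty$. For $t\le2t_*$ both solutions are uniformly Lipschitz in space. So, by \eqref{touch}, they are $O(\eta)$ outside $\Omega_1=e^{-\eta}\Omega\subset\Omega\cap\Omega'$.

In $\Omega_1$, the difference $u-u'$ solves a linear equation with bounded drift. Let $v$ solve this equation for $t>t_{l-1}$, with the same initial value and zero boundary values, and extend $v$ by zero. Then $|u-u'-v|\le C\eta$ by the maximum principle, and $\|\nabla v(t_l)\|_\infty\le Ce_{l-1}$ by linear parabolic regularity. The first grid now gives
$$e_l\le C\eta+Cr^\kappa e_{l-1}.$$
After $J$ steps, $e_J\le C\eta+Cr^{\kappa J}\le C\eta$.

\textit{Step 3: Comparison with a dilated solution.} The function
$$\tilde u(x,t)=e^{(1-\beta)\eta}u'\bigl(e^{-\eta}x,\ T'+e^{-2\eta}(t-T)\bigr)$$
is a nonnegative solution in $e^\eta\Omega'\supset\Omega$, up to time $T$. By Step 2 and (F2), $\tilde u\ge u-C_1\eta$ at $t=t_*$, with $C_1$ independent of $R$ and $r$. By comparison,
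$$W=\tilde u-u+C_1\eta\ge0\qquad\text{in }\Omega\times[t_*,T).$$
By \eqref{touch}, $e^{-\eta}a$ is within $C\eta_1$ of $\partial\Omega'$. The bound $u'\le C\delta^{1-\beta}$ in $\Omega'$ then gives
\begin{equation}\label{upper}
\limsup_{x\to a,\ t\to T}W\le C\eta.
\end{equation}

We have $a\cdot\nu(a)\le-c$. By Lemma \ref{flat} and interior estimates, for small $R$,
$$x\cdot\nabla u\le-cR^{-\beta}\qquad\text{in }B(a+R\nu(a),R/2)\times(T-4R^2,T).$$
Choose a point $(\bar x,\bar t)$ of the second grid in $B(a+R\nu(a),R/4)\times(T-3R^2,T-2R^2)$. At the point $(e^\eta\bar x,\ T+e^{2\eta}(\bar t-T'))$ we have $\tilde u\ge u'(\bar x,\bar t)\ge u(\bar x,\bar t)-\eta$. Using the bound on $u_t$, we find that at this point
$$W\ge u(\bar x,\bar t)-u(e^\eta\bar x,\bar t)-C\eta\ge c\eta R^{-\beta}-C\eta\ge\tfrac c2\eta R^{-\beta},$$
provided that $R$, and then $r$, are small.

By (F2), $W$ solves a linear equation with drift $O(1/\delta)$. The parabolic Harnack inequality therefore gives
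$$W(\cdot,T-R^2)\ge c\eta R^{-\beta}f_0(x'/R,y/R).$$
Also $\Lin_uW\ge0$ by \eqref{convex}, so $W\ge c\eta R^{-\beta}w_{f_0}^R$ for $T-R^2<t<T$. By \eqref{ell}, $\ell_a(w_{f_0}^R)\ge c$ for small $R$. Hence
$$\limsup_{x\to a,\ t\to T}W\ge c\eta R^{-\beta}.$$
If $R$ was chosen small enough, this contradicts \eqref{upper}. Thus each $Z_j$ is nowhere dense, and the theorem is proved. \qed

\end{document}
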